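\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{claim}[equation]{Claim}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\Ahat}{\widehat A}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Int}{int}

\begin{document}

\title[Exhaustions and a finiteness theorem]
{Positive scalar curvature exhaustions and a finiteness theorem for noncompact manifolds}
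\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In every dimension $n\ge4$ we construct a contractible manifold which is exhausted by compact domains with collared metrics of positive scalar curvature, but which has no complete metric whose scalar curvature is nonnegative outside a compact set. The range of dimensions is optimal. The obstruction is an extension of Huber's finiteness theorem to spin manifolds of any dimension. The same construction gives a contractible $4$-manifold, not homeomorphic to $\R^4$, with a complete metric of uniformly positive scalar curvature.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\kappa$ denote the scalar curvature of a complete Riemannian metric on a manifold $M$. When $M$ is closed, the obstructions to $\kappa>0$ come chiefly from minimal hypersurfaces \cite{SY79} and from the Dirac operator \cite{GL83}. When $M$ is noncompact, several conditions must be distinguished. In decreasing order of strength, one may ask that $\kappa$ be uniformly positive, that it be positive, or that it be \emph{nonnegative at infinity}, meaning nonnegative outside a compact set. The last condition is awkward for both methods. A minimal hypersurface may enter the region where $\kappa<0$, and the Dirac operator need not be Fredholm.

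A \emph{positive scalar curvature exhaustion} of $M$ is a sequence of compact codimension zero submanifolds $M_k\subset\Int M_{k+1}$ with union $M$, each of which has a metric with $\kappa>0$ that is a product near the boundary. The metrics need not be related to each other. Chang, Weinberger and Yu \cite[Theorem 4.3]{CWY} used a $\varprojlim^1$ index to find a manifold with such an exhaustion and no complete metric of uniformly positive scalar curvature. Weinberger, Xie and Yu \cite[Theorem 1.1]{WXY} refined the example to give a negative answer to Gromov's compactness question \cite[\S3.6.1]{Gromov}. Both constructions rely on high-dimensional surgery. Both obstructions require a positive lower bound for $\kappa$, as does the recent obstruction at infinity of Chow \cite{Chow}. A contractible example without positive scalar curvature is announced in the introduction of \cite{CWY}, with no dimension specified; we have not seen a proof of that announcement.

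Our main result, Theorem \ref{main}, is that \emph{for every $n\ge4$ there is a contractible $n$-manifold which has a positive scalar curvature exhaustion, but has no complete metric whose scalar curvature is nonnegative at infinity.} Thus uniformity, strict positivity and any assumption on a compact set can all be dropped from the theorem of Chang, Weinberger and Yu. These manifolds also satisfy the hypothesis of Gromov's compactness question, so the theorem of Weinberger, Xie and Yu is strengthened in the same way. There is no orientable example of dimension less than four (Proposition \ref{low}).

In Sections 2 and 3 we develop the obstruction. We show that, if a complete spin manifold has nonnegative scalar curvature at infinity, then the $\Ahat$-pairing between $H^1_c(M;\R)$ and the algebra generated by $H^1(M;\R)$ has finite rank (Theorem \ref{finite}). For surfaces this is the finite connectivity proved by Huber \cite{Huber}. It follows that the product of a torus with a surface of infinite type has no such metric. Gromov considers this product in his discussion of positive scalar curvature at infinity in \cite{Gromov}, and leaves the nonexistence conjectural.

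The proof stretches the metric along the graph of a multivalued function. The equation for the graph is a version of the regularized Jang equation of Schoen and Yau \cite{SY81}, and graphs are used to shorten differentials in \cite{OpenAI}. We then estimate a spectral flow, in the spirit of Vafa and Witten \cite{VW}, for a pair of Dirac operators coupled by a potential as in \cite{Cecchini,CZ,Shi}. The new step is to choose the cohomology class of the graph by the Borsuk--Ulam theorem, in such a way that the stretching stays bounded on the region of negative curvature.

In Section 4 we construct the examples. They are increasing unions of copies of $S^{n-2}\times D^2$, modeled on the Whitehead manifold, and the embeddings are obtained from the figure-eight knot by repeated twist-spinning. In Section 5 a different choice of embedding yields, for each $n\ge4$, a contractible manifold other than $\R^n$ with a complete metric of uniformly positive scalar curvature. Such manifolds were found for $n\ge6$ by Deng \cite{Deng} and by Sweeney (see the account in \cite{Chen}). The case $n=4$ gives a negative answer to a question raised in \cite{CWY10} and again in \cite[Question 1.5]{CMM}.

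All manifolds are smooth. Cohomology has real coefficients unless otherwise stated.

\section{Graph deformations of a Riemannian metric}

This section has two purposes. The first is to make a prescribed cohomology class short, at almost no cost in scalar curvature. The second is to show that finitely many conditions keep this deformation bounded on a given compact set.

Let $(Z,g)$ be a Riemannian manifold of dimension $n\ge2$, and let $\alpha$ be a smooth closed $1$-form. Put
\[
W=(1+|\alpha|^2)^{1/2},\qquad g_\alpha=g+\alpha\otimes\alpha,\qquad H=\Div(\alpha/W).
\]
A subscript $\alpha$ refers to the metric $g_\alpha$, and $\Delta=\Div\nabla$. For every covector $\xi$ we have
\begin{equation}\label{short}
|\xi|_\alpha\le|\xi|,\qquad \langle\xi,\alpha\rangle_\alpha=W^{-2}\langle\xi,\alpha\rangle,\qquad |\alpha|_\alpha<1.
\end{equation}
Locally $\alpha=du$, and $g_\alpha$ is the induced metric on the graph of $u$ in $Z\times\R$. The graph has mean curvature $H$, and its upward unit normal $\nu$ has vertical component $W^{-1}$. Let $\mathrm{II}$ be its second fundamental form, and set $Q=|\mathrm{II}|^2+\Ric(\nu,\nu)$. Note that $Q\ge-|\Ric_g|$. The Jacobi equation for vertical translations and the Gauss equation read
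\begin{equation}\label{jacobi}
W\Delta_\alpha W^{-1}=-Q-\frac{\langle dH,\alpha\rangle}{W},
\qquad
2Q=\kappa-\kappa_\alpha+H^2+|\mathrm{II}|^2.
\end{equation}

\begin{prop}\label{graph}
Let $Z$ be closed and let $\tau>0$. For every smooth closed $1$-form $a$ there is a unique smooth function $v=v_\tau(a)$ such that $\alpha=a+dv$ satisfies
\begin{equation}\label{pde}
\Div(\alpha/W)=\tau v.
\end{equation}
The map $a\mapsto v_\tau(a)\in C^0(Z)$ is odd, and it is continuous on each finite-dimensional space of forms. For every Lipschitz function $f$ we have
\begin{equation}\label{stability}
\int_Z\bigl(2|df|_\alpha^2+\kappa_\alpha f^2\bigr)\,d\Vol_\alpha\ge\int_Z\bigl(\kappa-2\tau|a|\bigr)f^2\,d\Vol_\alpha.
\end{equation}
\end{prop}

\begin{proof}
The left side of \eqref{pde} is $W^{-1}(g^{ij}-W^{-2}\alpha^i\alpha^j)\nabla_i\alpha_j$. The maximum principle therefore gives uniqueness, and it gives the bound $\tau|v|\le n\sup|\nabla a|$. At a maximum point of $W$, formula \eqref{jacobi} yields
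\[
\tau\langle\alpha-a,\alpha\rangle/W\le\sup|\Ric_g|.
\]
Since $|\alpha|^2/W\ge|\alpha|-1$, it follows that $|\alpha|\le1+\sup|a|+\tau^{-1}\sup|\Ric_g|$ everywhere. The H\"older gradient estimate \cite[Theorem 13.1]{GT} and the Schauder estimates now bound all derivatives of $v$.

The linearization of \eqref{pde} has the form $w\mapsto\Div(S\nabla w)-\tau w$ with $S$ positive definite, so it is invertible. The continuity method along $ta$, $0\le t\le1$, produces a solution. Continuity in $a$ follows from the implicit function theorem, and oddness follows from uniqueness.

For any smooth $\phi>0$, integration by parts gives $\int|df|_\alpha^2\ge-\int f^2\phi^{-1}\Delta_\alpha\phi$. Take $\phi=W^{-1}$. By \eqref{jacobi},
\[
-\phi^{-1}\Delta_\alpha\phi=Q+\tau\langle\alpha-a,\alpha\rangle/W\ge\tfrac12(\kappa-\kappa_\alpha)-\tau|a|,
\]
which proves \eqref{stability}.
\end{proof}

\begin{lem}\label{control}
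Let $K'$ be a compact Riemannian manifold with boundary, of dimension $n\ge2$, and let $K\subset\Int K'$ be compact. There are an integer $N$, an odd continuous map $\Phi\colon C^0(K')\to\R^N$ and a constant $C$ with the following property. If $0<\tau\le1$ and $v$ is a smooth function on $K'$ with
\[
\Div\frac{dv}{(1+|dv|^2)^{1/2}}=\tau v,\qquad \Phi(v)=0,
\]
then $\|v\|_{C^2(K)}\le C$.
\end{lem}

\begin{proof}
Choose compact smooth domains with $K\subset K_1\subset K_2\subset K'$, each set lying in the interior of the next. All constants below depend only on these sets and the metric. We write $\alpha=dv$.

Let $\chi\ge0$ be a cutoff function supported in $\Int K'$, and let $f$ be a nondecreasing piecewise linear function with $f(0)=0$. We put $f'=0$ at the break points. Multiply the equation by $\chi f(v)$ and integrate. Since $vf(v)\ge0$ and $|dv|\le1+|dv|^2/W$, we obtain
\begin{equation}\label{energy}
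\int\chi\,|d(f(v))|\le\int\chi f'(v)+\int|f(v)|\,|d\chi|.
\end{equation}

Let $\theta(t)=\max(-1,\min(1,t))$. We first show, by De Giorgi's iteration, that there is $\eta>0$ such that
\begin{equation}\label{degiorgi}
\|\theta(v)\|_{L^1(K_2)}\le\eta\quad\Longrightarrow\quad|v|\le2\ \text{on }K_1.
\end{equation}
Let $U_j$ be the $2^{-j}r$-neighborhood of $K_1$, where $r$ is chosen so that $U_0\subset K_2$. Put $k_j=2-2^{-j}$ and $m_j=\Vol(U_j\cap\{v>k_j\})$. Let $f_j$ be $0$ below $k_j$, $1$ above $k_{j+1}$ and linear in between. Let $\chi_j$ be a cutoff supported in $U_j$ and equal to $1$ on $U_{j+1}$, with $|d\chi_j|\le C2^j$. The Sobolev inequality and \eqref{energy} give
\[
m_{j+1}^{(n-1)/n}\le C\|\chi_jf_j(v)\|_{W^{1,1}}\le C2^jm_j.
\]
Hence $m_j\to0$ if $m_0$ is at most a fixed number $\eta>0$. Since $m_0\le\|\theta(v)\|_{L^1(K_2)}$, and since the same argument applies to $-v$, this proves \eqref{degiorgi}.

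By \eqref{energy} with $f=\theta$, the function $\theta(v)$ lies in a fixed ball $\mathcal B$ of $W^{1,1}(K_2)$. Let $\phi_1,\phi_2,\dots$ be dense in $C^0(K_2)$. There is an $N$ such that every $w\in\mathcal B$ orthogonal to $\phi_1,\dots,\phi_N$ satisfies $\|w\|_{L^1}\le\eta$. Otherwise, because $\mathcal B$ is precompact in $L^1$, some nonzero integrable function would be orthogonal to every $\phi_i$. Define
\[
\Phi(v)=\Bigl(\int_{K_2}\theta(v)\phi_i\Bigr)_{1\le i\le N}.
\]
Then $\Phi(v)=0$ implies that $|v|\le2$ on $K_1$.

We bound the gradient by Korevaar's method \cite{Korevaar}. Let $\chi\colon K_1\to[0,1]$ be a smooth cutoff which equals $1$ near $K$ and $0$ near $\partial K_1$. The function $\zeta=v+6\chi-3$ is at least $1$ where $\chi=1$, and is negative on $\partial K_1$. Thus, for $L>0$, the function $(e^{L\zeta}-1)W$ has a positive maximum at an interior point $p$ of $K_1$. Here $\langle dH,\alpha\rangle=\tau|dv|^2\ge0$, so \eqref{jacobi} gives $\Delta_\alpha W^{-1}\le CW^{-1}$. At $p$ we therefore have $\Delta_\alpha e^{L\zeta}\le C(e^{L\zeta}-1)$, and hence
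\[
L^2|d\zeta|_\alpha^2+L\Delta_\alpha\zeta\le C.
\]
The function $\zeta$ is the restriction to the graph of $t+6\chi(x)-3$, and $|H|\le2$. It follows that $|\Delta_\alpha\zeta|\le C$. By \eqref{short},
\[
|d\zeta|_\alpha\ge W^{-2}\bigl(|dv|^2+6\langle d\chi,dv\rangle\bigr)\ge\tfrac12
\]
wherever $W$ exceeds a fixed constant $W_0$. If we fix $L$ large enough, we must then have $W(p)\le W_0$. This bounds $W$ on $\{\chi=1\}$. The interior H\"older gradient estimate and the Schauder estimates complete the proof.
\end{proof}

\section{A finiteness theorem for noncompact manifolds}

We now combine the graph deformation with the Dirac operator. Let $\Lambda(M)$ denote the unital subalgebra of $H^*(M)$ generated by $H^1(M)$.

\begin{thm}\label{finite}
Let $M$ be a connected spin manifold without boundary, of dimension $n\ge2$. If $M$ has a complete metric whose scalar curvature is nonnegative at infinity, then the pairing
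\[
H^1_c(M)\times\Lambda(M)\to\R,\qquad(c,b)\mapsto\langle\Ahat(M)\,c\,b,[M]\rangle
\]
has finite rank.
\end{thm}

\begin{proof}
We may assume that $M$ is noncompact. The pairing of $M$ is a restriction of the pairing of $M\times S^1$, so we may also assume that $n$ is odd.

We first make $\kappa$ strictly positive at infinity. Let $B$ be a small closed ball. Choose smooth compactly supported functions $f_j\ge0$ on $M\setminus B$ with no common zero. The Dirichlet Green's function of $M\setminus B$ provides functions $w_j\ge0$ with $\Delta w_j=-f_j$. Sum the $w_j$ with rapidly decreasing positive coefficients, and cut off the sum near $B$. The result is a smooth function $w\ge0$ on $M$ with $\Delta w<0$ outside a compact set. Multiplying the metric by $(1+w)^{4/(n-2)}$, we obtain a complete metric $g$ with $\kappa>0$ outside a compact set.

Let $K$ be a finite union of closed coordinate balls such that $\kappa>0$ on $M\setminus\Int K$. Let $K'$ be a compact smooth domain with $K\subset\Int K'$, and let $N$ and $\Phi$ be given by Lemma \ref{control}. Consider the subspace
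\[
\mathcal N=\{a\in H^1(M):\langle\Ahat(M)\,c\,b\,a,[M]\rangle=0\text{ for all }c\in H^1_c(M),\ b\in\Lambda(M)\}.
\]
The pairing factors through the quotient of $\Lambda(M)$ by the ideal generated by $\mathcal N$. It therefore suffices to prove that $\mathcal N$ has finite codimension.

Suppose that it does not. Since $H^1(K')$ is finite-dimensional, there is a subspace $\mathcal A\subset H^1(M)$ of dimension $N+1$ which restricts to zero on $K'$ and satisfies $\mathcal A\cap\mathcal N=0$. Choose finitely many pairs $(c_j,b_j)$ such that the functionals
\begin{equation}\label{functionals}
a\mapsto\langle\Ahat(M)\,c_jb_j\,a,[M]\rangle
\end{equation}
have no common zero on $\mathcal A\setminus0$. By linearity, we may suppose that $c_j$ is represented by a smooth map $u_j\colon M\to S^1$ which equals $1$ outside a compact set $K''\supset K'$. We may also suppose that $b_j$ is a product of classes of degree one. Their number is odd, because $n$ is odd.

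Next we pass to a closed manifold with a potential. By completeness there is a smooth proper function $r\colon M\to[0,\infty)$ which vanishes near $K''$ and satisfies $|dr|\le1$. Choose $\varepsilon>0$ with $\kappa\ge8\varepsilon$ on $\{r\le2\}\setminus\Int K$. Let $\Omega$ be a compact connected smooth domain whose interior contains $\{r\le3+2/\varepsilon\}$. Let $Z$ be the double of $\Omega$. It is a closed spin manifold, and we give it any smooth metric $g$ extending the metric on $\Omega$.

Choose $L>\varepsilon$ with $L^2+\kappa/4>0$ on $Z$. The solution of $y'=y^2/2$ with initial value $\varepsilon$ blows up after time $2/\varepsilon$. Hence there is a smooth nondecreasing function $h$ with $h=0$ near $0$ and
\[
h'\le\varepsilon\ \text{on }[0,2],\qquad h'\le h^2/2\ \text{on }[2,\infty),\qquad h=L\ \text{on }[3+2/\varepsilon,\infty).
\]
Put $\psi=h\circ r$ on $\Omega$ and $\psi=L$ on the rest of $Z$. Then $\psi$ vanishes near $K''$, and there is $\delta>0$ such that
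\begin{equation}\label{potential}
V:=\tfrac14\kappa+\psi^2-|d\psi|\ge4\delta^2\qquad\text{on }Z\setminus\Int K.
\end{equation}

Extend each $u_j$ to $Z$ by the constant $1$, and extend cohomology classes from $\Omega$ to $Z$ by the folding map. This does not change the functionals \eqref{functionals}. We regard $\mathcal A$ as a space of closed forms on $Z$ which vanish on $K'$. After expanding the $b_j$ in integral classes of $Z$ and reindexing, we may suppose that $c_jb_j$ is the pullback of the top class under a smooth map $(u_j,u_j')\colon Z\to S^1\times\T^{p_j-1}$, where $p_j$ is even.

A torus of positive even dimension $p$ has Hermitian bundles $F$ of arbitrarily small curvature for which $\ch F-\operatorname{rank}F$ is a nonzero multiple of the top class. To obtain one, take a bundle on $S^p$ with nonzero top Chern character, pull it back by a strongly contracting map of degree one from a large finite cover of the torus, and push it forward to the torus. For such a bundle $F_j$ on $\T^{p_j}$, put
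\[
E_j=(u_j,u_j')^*F_j,\qquad E_j'=(1,u_j')^*F_j.
\]
These bundles and their connections coincide outside $K''$. The functionals
\[
I_j(a)=\langle\Ahat(Z)(\ch E_j-\ch E_j')[a],[Z]\rangle
\]
have no common zero on $\mathcal A\setminus0$. We take the curvatures so small that the twisting term in the Lichnerowicz formula has norm at most $\delta^2$ for every metric $g'\ge g$. This is possible because a $g'$-unit vector has $g$-length at most one.

All of these choices are now fixed. Let $\lambda>0$, and put $\tau=\min(1,\delta^2/\lambda)$. The map $a\mapsto\Phi(v_\tau(a)|_{K'})$ is odd and continuous on the $N$-sphere $\{a\in\mathcal A:\sup|a|=\lambda\}$. By the Borsuk--Ulam theorem it has a zero $a_\lambda$. Put $v=v_\tau(a_\lambda)$ and $\alpha=a_\lambda+dv$. Since $\alpha=dv$ on $K'$, Lemma \ref{control} shows that
\begin{equation}\label{bounded}
g_\alpha|_K\text{ is bounded in }C^1\text{ independently of }\lambda.
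\end{equation}

Fix $j$, and let $\beta$ be any closed real $1$-form on $Z$. Let $D_\beta$ and $D'_\beta$ be the Dirac operators of $g_\alpha$ twisted by $E_j$ and $E_j'$, with $i\beta$ added to both connections. The bundles agree on the support of $\psi$, so we can form the self-adjoint elliptic operator
\[
B_\beta=\begin{pmatrix}D_\beta&\psi\\ \psi&-D'_\beta\end{pmatrix}.
\]

\begin{claim}\label{count}
The number of eigenvalues of $B_\beta$ in $[-\delta,\delta]$, counted with multiplicity, is bounded by a constant $N'$ independent of $\lambda$ and $\beta$.
\end{claim}

\begin{proof}
All integrals here are taken with respect to $g_\alpha$. The off-diagonal entries of $B_\beta^2$ are Clifford multiplication by $\pm d\psi$. By the Lichnerowicz formula and \eqref{short},
\[
\|B_\beta s\|^2\ge\int_Z|\nabla s|^2+\int_Z\bigl(\tfrac14\kappa_\alpha+\psi^2-|d\psi|-\delta^2\bigr)|s|^2.
\]
Apply \eqref{stability} to $f=|s|$, and use Kato's inequality and $\tau|a_\lambda|\le\delta^2$. This gives
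\[
\|B_\beta s\|^2\ge\frac12\int_Z|\nabla s|^2+\int_Z(V-2\delta^2)|s|^2.
\]
Let $\mathcal E$ be the spectral subspace of $B_\beta$ for $[-\delta,\delta]$. By \eqref{potential}, every $s\in\mathcal E$ satisfies
\[
\frac12\int_Z|\nabla s|^2+\delta^2\int_{Z\setminus K}|s|^2\le C\int_K|s|^2,
\]
where $C=3\delta^2+\sup_K|V|$. In particular, restriction to $K$ is injective on $\mathcal E$.

On each of the balls $K_i$ which make up $K$, remove $\beta$ by a gauge transformation. Trivialize $E_j$ and $E_j'$ by fixed unitary frames, and trivialize the spinor bundle by orthonormalizing the coordinate frame. By \eqref{bounded} and $g_\alpha\ge g$, the metric is uniformly equivalent to $g$ on $K_i$ and the connection forms are uniformly bounded. Thus $\mathcal E$ embeds in a fixed Sobolev space $\bigoplus_iW^{1,2}(K_i;\mathbb C^m)$, as a subspace on which $\|s\|_{W^{1,2}}\le C'\|s\|_{L^2}$. The constant $C'$ does not depend on $\lambda$ or $\beta$. Rellich's theorem bounds the dimension of such a subspace.
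\end{proof}

Suppose now that $\beta$ has rational periods and that $|\beta|_\alpha\le1$. Choose $\ell\ge\delta$ so that $\ell\beta/2\pi$ has integral periods. The endpoints of the path $B_{t\beta}$, $0\le t\le\ell$, are conjugate by a map $Z\to S^1$. This map commutes with the potential, so we can scale $\psi$ to zero without changing the spectral flow. The spectral flow of a loop of Dirac operators is, up to sign, the index of the associated operator on $Z\times S^1$ \cite[\S7]{APS}. By the index theorem, the spectral flow of our path is $\pm\ell I_j(\beta)/2\pi$.

On the other hand, $\|B_{t\beta}-B_{t'\beta}\|\le|t-t'|$. On a parameter interval of length at most $\delta$, only eigenvalues which start in $[-\delta,\delta]$ can reach zero. By Claim \ref{count}, the spectral flow has absolute value at most $N'(\ell/\delta+1)\le2N'\ell/\delta$. Therefore $|I_j(\beta)|\le4\pi N'/\delta$.

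Since $|\alpha|_\alpha<1$ on the compact manifold $Z$, the form $\alpha$ is a smooth limit of such forms $\beta$. It is cohomologous to $a_\lambda$, so $|I_j(a_\lambda)|$ is bounded independently of $\lambda$ for each $j$. But $\max_j|I_j|$ is a norm on $\mathcal A$, and $\sup|a_\lambda|=\lambda$. We reach a contradiction as $\lambda\to\infty$.
\end{proof}

\begin{cor}
Let $n\ge2$, and let $Y$ be a connected surface without boundary whose fundamental group is not finitely generated. Neither $Y\times\T^{n-2}$ nor the infinite connected sum $\T^n\#\T^n\#\cdots$ has a complete metric whose scalar curvature is nonnegative at infinity.
\end{cor}

\begin{proof}
After passing to a double cover, we may assume that $Y$ is orientable. Both manifolds are then spin. For the first, the pairing has infinite rank by Poincar\'e duality on $Y$. For the second, each summand supports $n$ classes in $H^1_c$ with nonzero product, and the supports for different summands are disjoint.
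\end{proof}

\begin{rem}
The rank in Theorem \ref{finite} can be arbitrarily large. The connected sum of $\R^n$ with any finite number of tori has a complete metric which is flat at infinity.
\end{rem}

\section{A contractible manifold without nonnegative scalar curvature at infinity}

The pairing of Theorem \ref{finite} vanishes on a contractible manifold. In this section we build contractible manifolds for which it has infinite rank on a finite cover of the end.

Write $X=S^{n-2}\times D^2$. By a \emph{knot} we mean an embedding $J\colon X\to S^n$. Its exterior is $E(J)=S^n\setminus\Int J(X)$, its group is $G(J)=\pi_1(E(J))$, and its meridian $\mu\in G(J)$ is the class of $\partial D^2$.

Let $n\ge4$, and represent $\gamma\in G(J)$ by an embedded circle in the interior of $E(J)$. Circles in $S^n$ are unknotted. We may therefore assume that $\gamma$ is the core of the second piece in the standard decomposition $S^n=X\cup(D^{n-1}\times S^1)$, and that $J(X)$ lies in the interior of the first piece. In this way $J$ determines an embedding
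\[
e_{J,\gamma}\colon X\to\Int X.
\]
The region $A(J,\gamma)=X\setminus\Int e_{J,\gamma}(X)$ is $E(J)$ with a tubular neighborhood of $\gamma$ removed. Its fundamental group is $G(J)$. The fundamental groups of its inner and outer boundaries are generated by loops representing $\mu$ and $\gamma$.

\begin{defn}
Let $M(J,\gamma)$ be the union of copies $M_0\subset M_1\subset\cdots$ of $X$, each embedded in the next by $e_{J,\gamma}$.
\end{defn}

\begin{lem}\label{union}
If $n\ge4$ and $\gamma$ lies in the commutator subgroup of $G(J)$, then $M(J,\gamma)$ is contractible and $\{M_k\}$ is a positive scalar curvature exhaustion.
\end{lem}

\begin{proof}
The degree of $e_{J,\gamma}$ on $X\simeq S^{n-2}$ is, up to sign, the linking number of $J$ and $\gamma$. This number is zero. Hence each inclusion $M_k\to M_{k+1}$ is null-homotopic, and all homotopy groups of the union vanish. For the metric on $M_k$, take the product of a round $S^{n-2}$ with a nonnegatively curved disk that is cylindrical near its boundary.
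\end{proof}

We will use the following familiar construction of knots.

\begin{lem}\label{handles}
Let $n\ge4$, and let
\[
G=\langle x_0,\dots,x_m\mid x_i=w_ix_0w_i^{-1},\ 1\le i\le m\rangle,
\]
where the $w_i$ are words in the generators. There is a knot $J$ in $S^n$ with group $G$ and meridian $x_0$, such that $E(J)\cup(D^{n-1}\times S^1)$ is the boundary of an orientable manifold $\mathcal H$ built from $D^{n+1}$ with $1$-handles and $2$-handles. The inclusion $E(J)\to\mathcal H$ is an isomorphism on fundamental groups.
\end{lem}

\begin{proof}
Build $\mathcal H$ from the presentation. Since $n\ge4$, we have $\pi_1(\partial\mathcal H)=\pi_1(\mathcal H)=G$. Attach one more $2$-handle along $x_0$. It cancels the $1$-handle $x_0$, and the remaining attaching circles become homotopic to $x_1,\dots,x_m$. Homotopic links are isotopic in a manifold of dimension at least four, so all the remaining handles cancel. The result is $D^{n+1}$, and the belt sphere of the extra handle is the required knot.
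\end{proof}

Let $\Alt_{n+1}$ be the alternating group, and put
\[
V_n=\Bigl\{x\in\Q^{n+1}:\sum x_i=0\Bigr\},\qquad\Gamma_n=V_n\rtimes\Alt_{n+1},\qquad\sigma=(1\,2\,3)\in\Alt_{n+1}.
\]
Let $y_1,\dots,y_n\in H^1(BV_n)$ be linear coordinates. Their product is invariant under $\Alt_{n+1}$, so it is the restriction of a unique class $\omega_n\in H^n(B\Gamma_n)$. As an $\Alt_{n+1}$-module, $V_{n+1}$ is $V_n\oplus\Q$. This gives an inclusion $\Gamma_n\times\Q\subset\Gamma_{n+1}$, under which $\omega_{n+1}$ restricts to the product of $\omega_n$ with a nonzero class in $H^1(B\Q)$.

Let $Y$ be a compact connected oriented $n$-manifold. Assume either that $Y$ is closed, or that $n\ge4$ and every boundary component is diffeomorphic to $S^{n-2}\times S^1$. The classifying space of the fundamental group of each boundary component is a circle. Thus a homomorphism $\rho\colon\pi_1(Y)\to\Gamma_n$ induces a map of pairs $(Y,\partial Y)\to(B\Gamma_n,\bigsqcup S^1)$, where the target is understood as a mapping cylinder. Circles have no cohomology in degrees $n-1$ and $n$, so $\omega_n$ lifts uniquely to the relative group. We define
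\[
\vol(Y,\rho)=\langle\rho^*\omega_n,[Y,\partial Y]\rangle.
\]
This number is additive under gluing along boundary components, and it is multiplicative under finite covers. It vanishes if $\rho$ has cyclic image, and it vanishes if $(Y,\rho)$ is an oriented boundary. In particular, for $n\ge4$ it is unchanged when a copy of $D^{n-1}\times S^1$ is attached or removed.

The next lemma is a higher-dimensional form of the theorem of Gonz\'alez-Acu\~na and Johnson on quotients of knot groups (see \cite{Johnson}).

\begin{lem}\label{buffer}
Let $n\ge4$ and $q\in\Gamma_n$. There are a knot $J$ in $S^n$ and a homomorphism $\rho\colon G(J)\to\Gamma_n$ such that $\rho(\mu)=\sigma$ and $\vol(E(J),\rho)=0$, and such that the image of $\rho$ is a perfect group containing $q$ and $\Alt_{n+1}$.
\end{lem}

\begin{proof}
Choose an integer $d>0$ so that $q$ belongs to $P=L\rtimes\Alt_{n+1}$, where $L=V_n\cap\frac1d\Z^{n+1}$. The normal closure of $\sigma$ in $P$ contains the simple group $\Alt_{n+1}$. It therefore contains $gx-x$ for all $g\in\Alt_{n+1}$ and $x\in L$. By double transitivity, these elements include all the generators
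\[
\tfrac1d(e_i-e_j)=\tfrac1d(e_i-e_k)-\tfrac1d(e_j-e_k)
\]
of $L$. So $\sigma$ normally generates $P$. Since $\Alt_{n+1}$ is perfect, $P$ is perfect.

The group $P$ is finitely generated, so it is generated by finitely many conjugates $p_0=\sigma,p_1,\dots,p_m$ of $\sigma$. Write $p_i=w_ip_0w_i^{-1}$, where $w_i$ is a word in $p_0,\dots,p_m$. Apply Lemma \ref{handles} to these words, and set $\rho(x_i)=p_i$. The volume vanishes because $\rho$ extends over $\mathcal H$.
\end{proof}

\begin{prop}\label{knot}
For every $n\ge4$ there are a knot $J$ in $S^n$, an element $\gamma$ of the commutator subgroup of $G(J)$, and a homomorphism $\rho\colon G(J)\to\Gamma_n$ whose image contains $\Alt_{n+1}$, such that
\[
\rho(\mu)=\rho(\gamma)=\sigma,\qquad\vol(E(J),\rho)\ne0.
\]
\end{prop}

\begin{proof}
For a knot $J$ in $S^n$ with $n\ge3$, let $\Sigma(J)$ be the threefold cyclic branched cover. Put $\overline G(J)=G(J)/\langle\!\langle\mu^3\rangle\!\rangle$. Then $\pi_1(\Sigma(J))$ is the kernel of the linking homomorphism $\mathrm{lk}\colon\overline G(J)\to\Z/3$. Consider the following assertion.
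\begin{quote}
$(*)_n$\quad There are a knot $J$ in $S^n$ and a homomorphism $\rho\colon\overline G(J)\to\Gamma_n$ with $\vol(\Sigma(J),\rho)\ne0$.
\end{quote}
For $n\ge4$, the proposition in dimension $n$ implies $(*)_n$. Indeed, $\Sigma(J)$ is the union of a threefold cover of $E(J)$ with the simply connected manifold $X$, so its volume is $3\vol(E(J),\rho)$. It remains to prove $(*)_3$, and to deduce the proposition in dimension $n+1$ from $(*)_n$.

Let $J$ be the figure-eight knot. The orbifold with underlying space $S^3$ and cone angle $2\pi/3$ along $J$ is Euclidean, and $\Sigma(J)$ is the Hantzsche--Wendt flat manifold, whose holonomy group is $(\Z/2)^2$ \cite{Dunbar,Zimmermann}. Thus $\overline G(J)$ is a crystallographic group. Its point group is an extension of $\Z/3$ by the normal subgroup $(\Z/2)^2$ and is generated by elements of order three, so it is $\Alt_4$. The rational span of the translation lattice is a faithful three-dimensional representation of $\Alt_4$, and so it is isomorphic to $V_3$. Since $H^2(\Alt_4;V_3)=0$, the inclusion of the lattice in $V_3$ extends to an embedding $\rho\colon\overline G(J)\to\Gamma_3$. The torus defined by the lattice has nonzero volume and finitely covers $\Sigma(J)$. This proves $(*)_3$.

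Now let $(J,\rho)$ satisfy $(*)_n$, and let $J_1$ be the $3$-twist spin of $J$. Zeeman's theorem \cite{Zeeman} states that $J_1$ is a knot in $S^{n+1}$ whose exterior fibers over the circle. The fiber is $\Sigma(J)$ minus an invariant ball about a branch point, and the monodromy is a generating deck transformation. Hence the mapping torus $Y$ of this deck transformation on $\Sigma(J)$ is obtained from $E(J_1)$ by attaching $D^n\times S^1$, and
\[
G(J_1)=\pi_1(Y)\cong\{(g,k)\in\overline G(J)\times\Z:\mathrm{lk}(g)\equiv k\bmod3\}.
\]
Define $\rho_1(g,k)=(\rho(g),k)\in\Gamma_n\times\Q\subset\Gamma_{n+1}$. On the threefold cover $\Sigma(J)\times S^1$ of $Y$, the class $\rho_1^*\omega_{n+1}$ is the product of $\rho^*\omega_n$ with a nonzero class on the circle. Therefore $\vol(E(J_1),\rho_1)=\vol(Y,\rho_1)\ne0$.

The meridian of $J_1$ has an image $q\in\Gamma_{n+1}$ of infinite order. We correct this by taking a satellite. Let $(J_0,\rho_0)$ be given by Lemma \ref{buffer} for $q$ in dimension $n+1$, and choose $\gamma_0\in G(J_0)$ with $\rho_0(\gamma_0)=q$. The knot $J_2=J_1\circ e_{J_0,\gamma_0}$ has exterior
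\[
E(J_2)=A(J_0,\gamma_0)\cup E(J_1),
\]
where $\gamma_0$ is identified with the meridian of $J_1$. By van Kampen's theorem, $\rho_0$ and $\rho_1$ combine to a homomorphism $\rho_2$ on $G(J_2)$. Its volume is nonzero by additivity. The meridian of $J_2$ is that of $J_0$, so it maps to $\sigma$. Finally, the image of $\rho_0$ is perfect and contains $\Alt_{n+1}$, so some element $\gamma$ of the commutator subgroup also maps to $\sigma$.
\end{proof}

\begin{thm}\label{main}
For every $n\ge4$ there is a contractible $n$-manifold $M$ without boundary which has the following properties.
\begin{enumerate}
\item $M$ has a positive scalar curvature exhaustion by copies of $S^{n-2}\times D^2$.
\item For every compact set $K\subset M$ and every $R>0$, there is a metric on $M$ with $\kappa\ge1$ in which the closed $R$-neighborhood of $K$ is compact.
\item $M$ has no complete metric whose scalar curvature is nonnegative outside a compact set.
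\end{enumerate}
\end{thm}

Property (2) is the hypothesis of Gromov's compactness question.

\begin{proof}
Take $J$, $\gamma$ and $\rho$ from Proposition \ref{knot}, and let $M=M(J,\gamma)$. Lemma \ref{union} gives contractibility and (1).

For (2), choose $k$ with $K\subset\Int M_k$. Scale the metric on $M_k$ so that $\kappa\ge2$, and lengthen its collar until $K$ is at distance more than $R$ from the boundary. It suffices to extend this metric to $M$ with $\kappa>1$. We use Gromov's $h$-principle for open, diffeomorphism-invariant relations on an open manifold. It holds relative to a closed set if every component of the complement has an exit to infinity \cite[\S7.2]{EM}. This is the case for $M_k$. A formal extension exists, because $\kappa$ is a nonconstant affine function of the second derivatives of the metric. Hence the required extension exists.

For (3), write $U=M\setminus\Int M_0=A_1\cup A_2\cup\cdots$, where each $A_k$ is a copy of $A=A(J,\gamma)$. The loop $\gamma$ of $A_k$ is identified with the loop $\mu$ of $A_{k+1}$. Since $\rho(\gamma)=\rho(\mu)$, the copies of $\rho$ combine to a homomorphism $\pi_1(U)\to\Gamma_n$. The inverse image of $V_n$ defines a connected finite cover $\widehat U$ of $U$. It is a union of copies $\widehat A_k$ of one connected finite cover $\widehat A_0$ of $A$.

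The fundamental group of each boundary component of $\widehat A_0$ is generated by a conjugate of $\mu^3$ or $\gamma^3$, and $\rho$ kills these elements. Thus $\rho$ is induced by a map $(\widehat A_0,\partial\widehat A_0)\to(BV_n,*)$. The coordinates $y_i$ pull back to classes $z_i\in H^1(\widehat A_0,\partial\widehat A_0)$, and
\[
\langle z_1\cdots z_n,[\widehat A_0,\partial\widehat A_0]\rangle=\vol(\widehat A_0,\rho)=|\Alt_{n+1}|\,\vol(E(J),\rho)\ne0.
\]

The boundary of $\widehat U$ consists of finitely many copies of $S^{n-2}\times S^1$. Fill each with $D^{n-1}\times S^1$, and call the resulting manifold $M'$. The spin structure of $M$ lifts to $\widehat U$. It extends over the fillings, since every spin structure on $S^{n-2}\times S^1$ extends over $D^{n-1}\times S^1$ when $n\ge4$. Extend the classes $z_i$ on $\widehat A_k$ by zero to classes $z_{i,k}\in H^1_c(M')$. The number
\[
\langle\Ahat(M')\,z_{1,k}\,z_{2,l}\cdots z_{n,l},[M']\rangle
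\]
is nonzero for $k=l$ and is zero otherwise. Hence the pairing of Theorem \ref{finite} has infinite rank on $M'$.

Suppose that $M$ had a complete metric with nonnegative scalar curvature at infinity. Lift it to $\widehat U$ and extend it in any way over the compact fillings. The result is a complete metric on $M'$ with nonnegative scalar curvature at infinity, which contradicts Theorem \ref{finite}.
\end{proof}

The classification of closed $3$-manifolds of positive scalar curvature shows that the dimension cannot be lowered.

\begin{prop}\label{low}
A connected noncompact orientable manifold of dimension at most three with a positive scalar curvature exhaustion has a complete metric of uniformly positive scalar curvature.
\end{prop}

\begin{proof}
In dimension at most two a product collar is flat, so there is no such exhaustion. In dimension three, each $\partial M_k$ is a union of spheres by the Gauss--Bonnet theorem. Cut $M$ along all these spheres. Let $P$ be one of the resulting compact pieces, and let $P'$ be obtained by capping its boundary with balls. Then $P'$ is a connected summand of a component of the double of some $M_k$.

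This double has positive scalar curvature. By \cite{GL83} and Perelman's work (see \cite{MT}), its components are connected sums of spherical space forms and copies of $S^2\times S^1$. By uniqueness of the prime decomposition, the same is true of $P'$. The construction of \cite{GL80} now gives $P$ a metric of positive scalar curvature with round cylindrical collars. Scale this metric so that $\kappa\ge2$, which makes the boundary radii at most $1$. Attach necks of length at least $1$ along which the radii increase slowly to $1$, keeping $\kappa\ge1$. The pieces then fit together to form the required metric.
\end{proof}

\section{A contractible manifold with uniformly positive scalar curvature}

We close by showing that the same exhaustion, with a different knot, can have the opposite behavior.

\begin{thm}
For every $n\ge4$ there is a contractible $n$-manifold which is not homeomorphic to $\R^n$, and which has a complete metric of uniformly positive scalar curvature and bounded geometry.
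\end{thm}

\begin{proof}
Apply Lemma \ref{handles} to the trefoil group
\[
G=\langle x_0,x_1\mid x_1=(x_0x_1)x_0(x_0x_1)^{-1}\rangle.
\]
Let $J$ be the resulting knot, and let $\gamma=x_0x_1^{-1}$. By Lemma \ref{union}, the manifold $M=M(J,\gamma)$ is contractible.

The group $G$ is torsion-free and nonabelian, so $\mu$ and $\gamma$ have infinite order. It follows that $\pi_1(M\setminus M_0)$ is an amalgamated product $G*_\Z G*_\Z\cdots$ into which every factor injects. In particular, each $\partial M_k$ with $k\ge1$ contains a loop that is essential in $M\setminus M_0$. So $M$ is not simply connected at infinity, and it is not homeomorphic to $\R^n$.

The closed manifold $\partial\mathcal H$ of Lemma \ref{handles} is obtained from $S^n$ by surgeries of codimension at least three. It therefore has positive scalar curvature \cite{GL80}. The region $A(J,\gamma)$ is the complement in $\partial\mathcal H$ of tubular neighborhoods of two framed circles, and these circles have codimension $n-1\ge3$. By the construction in the surgery theorem \cite{GL80,Gajer}, such a complement has a metric of positive scalar curvature which is a product near the boundary. On each boundary component it induces the product of a round $S^{n-2}$ with a circle, in the given framing.

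Any two such boundary metrics are isotopic through metrics of positive scalar curvature, and hence are concordant. After attaching cylinders, we may assume that both boundary metrics of $A(J,\gamma)$ equal the boundary metric of $M_0$. Use this one metric on every region $M_{k+1}\setminus\Int M_k$. The resulting metric on $M$ has positive scalar curvature and is periodic outside $M_0$. It is therefore complete, with bounded geometry and uniformly positive scalar curvature.
\end{proof}

\end{document}
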